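\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\qed}{\hfill\rule{1.1ex}{1.1ex}\medbreak}
\newcommand{\pf}[1]{\medskip\noindent{\it Proof#1:\/} }
\newcommand{\remark}{\medskip\noindent\underline{\it Remark:\/} }
\newcommand{\example}{\medskip\noindent\underline{\it Example:\/} }
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BC}{{\mathbb C}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\pl}{\partial}
\newcommand{\lb}{\lambda}
\newcommand{\Lb}{\Lambda}
\newcommand{\sg}{\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\iy}{\infty}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Difference equations, reflection groups and random walks in orthants}
\author{Claude}
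\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

{\em We show that, in any dimension, a non-singular walk with small steps
in an orthant can obey a complete system of linear difference equations only
if the reflections in its walls generate a finite group.}

\medskip

Adler and van Moerbeke \cite{AvM} derived, from the Virasoro constraints for
integrals over $U(n)$, linear difference equations with polynomial
coefficients for the number $b^{(k)}_{xy}$ of ways $n$ non-intersecting
walkers go from $x$ to $y$ in $k$ steps. The gaps between these walkers
perform a walk in an orthant. It is natural to ask which walks in an orthant
obey equations of this kind.

Let $d\geq2$. Take a set of steps ${\cal S}\subset\{-1,0,1\}^d$ with real
weights $w_s>0$, and a starting point $x\in\BZ_{>0}^d$. Set
\begin{equation}
 b^{(k)}_{xy}=\left\{\begin{array}{l}
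 \mbox{total weight of the walks with $k$ steps in $\cal S$}\\
 \mbox{which go from $x$ to $y$ and stay in $\BZ_{>0}^d$}
 \end{array}\right\},
\end{equation}
$$
 Q(u;t)=\sum_{k,y}b^{(k)}_{xy}\,u^yt^k,\qquad
 S(u)=\sum_{s\in\cal S}w_su^s,\qquad u=(u_1,\ldots,u_d).
$$
We assume throughout that the walk is {\em non-singular}, in the following
sense:
\begin{itemize}
\item[(H1)] $\cal S$ lies in no closed half-space bounded by a hyperplane
through $0$;
\item[(H2)] starting from $x$ and staying in the orthant, the walk can reach
points whose coordinates are all arbitrarily large.
\end{itemize}
The precise meaning of ``a complete system of difference equations'' is that
$Q$ is {\em D-finite}\footnote{A series is D-finite if its partial
derivatives of all orders span a finite-dimensional space over the field of
rational functions. This is equivalent to its coefficients being P-recursive
\cite{L2}. D-finiteness is preserved by sums, products, setting a variable
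equal to $0$, and taking the part with positive exponents \cite{L1,L2}.}.

Write $S=A_i^+u_i+A_i^0+A_i^-u_i^{-1}$, with coefficients free of $u_i$. By
(H1), $A_i^\pm\neq0$. The birational involution
\begin{equation}
 \sg_i:\quad u_i\longmapsto\frac{A_i^-}{A_i^+u_i},\qquad
 u_j\longmapsto u_j\quad(j\neq i)
\end{equation}
preserves $S$ and plays the role of a reflection in the $i$th wall. The group
$G=\langle\sg_1,\ldots,\sg_d\rangle$ is the {\em group of the walk}
\cite{FIM,BMM,BBKM}. It fixes the point $u_*$ where $S$ is minimal on
$(0,\iy)^d$, and its differentials at $u_*$ form a Euclidean reflection group
$H$.

\begin{theorem}\label{main}
For every $d\geq2$, every non-singular walk and all positive weights,
\begin{equation}
 \fbox{~~$Q$ is D-finite $\quad\Longrightarrow\quad$ $G$ is finite.~~}
\end{equation}
In that case $G\to H$ is an isomorphism.
\end{theorem}

For $d=2$ and unit weights this was conjectured by Bousquet-M\'elou and
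Mishna \cite{BMM} and proved by Kurkova and Raschel \cite{KR}, using elliptic
functions. Bostan, Raschel and Salvy \cite{BRS} gave a second proof, through
the irrationality of a critical exponent. See \cite{DHRS} for the Galois
theory and \cite{DER} for weighted walks.

Bostan, Bousquet-M\'elou, Kauers and Melczer \cite{BBKM} took up the same
question for $d=3$. There, more than ten million unweighted step sets have an
infinite group \cite{BKY,KW}. The elliptic curve is replaced by a surface,
and the critical exponent by an eigenvalue of a spherical triangle, which in
general cannot be computed \cite{BPRT}. To our knowledge, non-D-finiteness
for $d\geq3$ was known only in special cases, where the problem reduces to
the plane or this eigenvalue is explicit. The relation between $G$ and $H$ is
studied in \cite{GHR}. Theorem \ref{main} covers all non-singular models in
all dimensions, and its proof needs no information on the eigenvalue.

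The main ingredient is the {\em survival probability} of the walk whose step
$s$ has probability $w_su^s/S(u)$. Put
$$
 a(u)=u^x\,P_u(\mbox{the walk never leaves the orthant}).
$$
This function is positive in the chamber $\Om$ of those $u$ for which the
drift points into the orthant. If $Q$ is D-finite, so is $a$. Moreover, $a$
continues analytically across each wall of $\Om$ by an exact reflection
principle:
\begin{equation}
 \fbox{~~$a(\sg_iu)=-a(u)$.~~}
\end{equation}
So the functions $a\circ g$, $g\in G$, all solve one system of differential
equations, whose solution space has finite dimension. Being essentially
probabilities, they are also uniformly bounded. These facts constrain $G$ in
four successive steps:
$$
\begin{array}{c|l|l}
 \mbox{section}&\mbox{tool}&\mbox{conclusion}\\ \hline
 3&\mbox{monodromy around an edge of $\Om$}&\mbox{the angles of $\Om$ lie in
 $\pi\mathbb Q$}\\
 4.1&\mbox{singularities along the edges}&\mbox{$H$ is finite}\\
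 4.2&\mbox{boundedness and signs of $a\circ g^n$}&\mbox{$\ker(G\to H)$
 preserves the walls}\\
 5&\mbox{logarithmic forms on $\{S=\lb\}$}&\mbox{$\ker(G\to H)$ is trivial}
\end{array}
$$
$$\mbox{table 1}$$
For $d=2$, sections 2 and 3 already give the theorem.

Returning to non-intersecting walkers, we find in section 6 that the model of
\cite{AvM} is rigid:

\begin{corollary}\label{walkers}
Consider $n\geq3$ non-intersecting walkers in $\BZ$. At each instant one of
them makes a unit step, the $i$th walker having weight $p_i>0$ for a step to
the right and $q_i>0$ for a step to the left. The series $Q$ for the gaps
between the walkers is D-finite if and only if
$$p_1q_1=p_2q_2=\cdots=p_nq_n.$$
\end{corollary}

\remark Theorem \ref{main} concerns the full series $Q$. We do not treat its
specializations, such as the series of excursions, nor step sets contained in
a half-space. We make no claim about the converse, which is thought to fail
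for $d=3$; see \cite{BBKM,BKY}.

\section{A survival probability}

On $P=(0,\iy)^d$ we use the coordinates $\xi_i=\log u_i$, with coordinate
vectors $e_i$, and we put
$$
 v_i=\frac{\pl S}{\pl\xi_i}=A_i^+u_i-A_i^-u_i^{-1},\qquad
 B_{ij}=\frac{\pl^2S}{\pl\xi_i\pl\xi_j}.
$$
By (H1), $B$ is positive definite and $S$ grows exponentially in $|\xi|$.
Hence $u\mapsto v$ is an analytic diffeomorphism $P\to\BR^d$ sending $u_*$ to
$0$. For $\lb>S(u_*)$, the Gauss map $v/|v|$ is a diffeomorphism from
$\Lb_\lb=\{u\in P:S=\lb\}$ to the unit sphere. Define
$$
\begin{array}{ll}
 \mbox{the chamber}&\Om=\{v_l>0\mbox{ for all }l\},\\
 \mbox{the mirrors}&M_i=\{v_i=0\},\\
 \mbox{the walls}&W_i=\{v_i=0,\ v_l>0\mbox{ for }l\neq i\},\\
 \mbox{the edges}&E_{ij}=\{v_i=v_j=0,\ v_l>0\mbox{ for }l\neq i,j\}.
\end{array}
$$
For $d=2$ the only edge is the point $u_*$.

Each $\sg_i$ is an analytic diffeomorphism of $P$ with fixed set $M_i$. It
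changes the signs of $v_i$ and of $d\xi_1\wedge\cdots\wedge d\xi_d$. So each
$g\in G$ multiplies this form by a sign $\sgn g$. At a point of $M_i$, the
differential of $\sg_i$ is the $B$-orthogonal reflection in $e_i$. The angle
$\theta_{ij}\in(0,\pi)$ of $\Om$ at a point of $\overline{E_{ij}}$ is
measured with $B$:
\begin{equation}\label{angle}
 \cos\theta_{ij}=-B_{ij}/\sqrt{B_{ii}B_{jj}} .
\end{equation}
The set $\Om_i=\Om\cup W_i\cup\sg_i\Om$ is open and connected.

\subsection{The reflection principle}

Survival probabilities of tilted walks are a familiar source of harmonic
functions \cite{IL}. For Brownian motion in a Weyl chamber they are
alternating sums over the Weyl group \cite{BBO}. The main statement of this
section says that the alternating property holds across each wall, whatever
$G$ may be.

\begin{proposition}\label{reflection}
{\rm(i)} On $\Om$ the function $a$ is analytic, and $0<a(u)\leq u^x$.

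\noindent{\rm(ii)} The function $\tilde a_i$ equal to $a$ on $\Om$, to $0$ on
$W_i$ and to $-a\circ\sg_i$ on $\sg_i\Om$ is analytic on $\Om_i$.

\noindent{\rm(iii)} If $Q$ is D-finite, then on $\Om$ the function $a$
satisfies a system
\begin{equation}\label{system}
 \sum_{l=0}^{r_j}c_{jl}(u)\frac{\pl^lf}{\pl u_j^l}=0,\qquad j=1,\ldots,d,
\end{equation}
with real polynomial coefficients and $c_{jr_j}\neq0$.
\end{proposition}

\pf{} Consider the walks from $x$ which leave the orthant for the first time
at their last step. Let $\Phi_i(u;t)$ be the generating function of those for
which $i$ is the first vanishing coordinate of the end point. It has
non-negative coefficients and is free of $u_i$, and
\begin{equation}\label{kernel}
 (1-tS)\,Q=u^x-\sum_{i=1}^d\Phi_i .
\end{equation}
A walk of weight $w$ with $k$ steps and end point $y$ has $P_u$-probability
$wu^{y-x}S(u)^{-k}$. Therefore, on all of $P$,
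\begin{equation}\label{aF}
 a(u)=u^x-\sum_{i=1}^dF_i(u),\qquad F_i(u):=\Phi_i(u;1/S(u))\leq u^x .
\end{equation}
Clearly $F_i\circ\sg_i=F_i$.

By (\ref{aF}), the series $\Phi_i$ converges at
$t=1/\min_{u_i}S$, for all positive values of the other $u_j$. This minimum
is continuous in the $u_j$, and is smaller than $S(u)$ when $u\notin M_i$. So
for such $u$ the series is evaluated in the interior of its domain of
convergence. Thus $F_i$ is analytic on $P\setminus M_i$.

The mean step under $P_u$ is $v/S$. By the law of large numbers, $a(u)=0$ if
some $v_i<0$. If $u\in\Om$, the displacement of the walk is almost surely
bounded below in each coordinate, and then (H2) gives $a(u)>0$. This proves
(i).

Put $f_i=u^x-\sum_{j\neq i}F_j$, which is analytic near $W_i$. For $u\in\Om$
we have $v_i(\sg_iu)<0$, and so
$0=a(\sg_iu)=f_i(\sg_iu)-F_i(u)$. Hence
$$
 \tilde a_i=f_i-f_i\circ\sg_i\quad\mbox{on }\Om_i,
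$$
which proves (ii).

If $Q$ is D-finite, so is $\Phi=\sum\Phi_i$ by (\ref{kernel}). So are
$\Phi_1=\Phi|_{u_1=0}$, $\Phi_2=(\Phi-\Phi_1)|_{u_2=0}$, and so on. The
function $F_i$ is the composition of $\Phi_i$ with the dominant rational map
$u\mapsto((u_j)_{j\neq i},1/S)$. By the chain rule its derivatives span a
finite-dimensional space over $\BR(u)$. The same then holds for $a$, which
gives (iii). \qed

\subsection{The branches of the survival probability}

{\em From here to the end of section 4 we assume that $Q$ is D-finite.} Let
$\Sigma\subset P$ be the zero set of the polynomial $\Pi=\prod_jc_{jr_j}$,
and put $r=\prod_jr_j$. By a {\em solution} we mean an analytic solution of
(\ref{system}). Solving the equations in one variable at a time gives two
standard facts:
\begin{itemize}
\item on a connected open set, the solutions form a space of dimension at
most $r$;
\item a germ of a solution at a point of a simply connected open set
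$C\subset P\setminus\Sigma$ extends to $C$.
\end{itemize}
For $g\in G$ define the {\em branch}
$$
 a_g=(\sgn g)\;a\circ g\qquad\mbox{on }g^{-1}\Om .
$$
By Proposition \ref{reflection}(ii), $a_{\sg_ig}$ is the analytic
continuation of $a_g$ across $g^{-1}W_i$. By induction on the length of $g$,
{\em every branch is a solution}.

\begin{lemma}\label{bounded}
Let $C\subset P\setminus\Sigma$ be open, bounded and convex in the
coordinates $v$. There is a constant $K$ with the following property. If a
solution $f$ on $C$ agrees with some branch on a non-empty open set, then
$|f|\leq K$ on $C$.
\end{lemma}

\pf{} Let $K$ be the maximum of $u^x$ on the compact set
$\{S\leq\sup_CS\}$. Since $G$ preserves $S$, each branch is bounded by $K$ at
the points of $C$ where it is defined.

The sets $h^{-1}(M_i\cap M_j)$, $h\in G$, $i\neq j$, are countably many
submanifolds of codimension two. Pick a point $p\in C$ on none of them, near
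which $f$ is a branch. For almost every $q\in C$ the segment $[p,q]$ misses
them all. Since $f(p)\neq0$, the analytic function $f$ has finitely many
zeros on this segment.

Move from $p$ to $q$. If $f=a_h$ near the current point, this remains true
until we reach a wall $h^{-1}W_i$. Near that point
$f=(\sgn h)\,\tilde a_i\circ h$. So the point is a zero of $f$, and just
beyond it $f$ agrees with $a_h$ or with $a_{\sg_ih}$. This can happen only
finitely often. Hence $f(q)$ is zero or the value of a branch, and
$|f(q)|\leq K$. By continuity the bound holds on all of $C$. \qed

\section{Two reflections and an edge}

The main statement of this section is

\begin{proposition}\label{edge}
Let $i\neq j$.

\noindent{\rm(i)} The angle $\theta_{ij}$ is constant on
$\overline{E_{ij}}$ and is a rational multiple of $\pi$. On each plane
$\{u_l={\rm const},\ l\neq i,j\}$ meeting $E_{ij}$, the map $\sg_i\sg_j$ has
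finite order.

\noindent{\rm(ii)} If $\theta_{ij}$ is not of the form $\pi/m$ with $m$ an
integer, then $a|_\Om$ has no analytic extension to a neighborhood of any
point of $E_{ij}$.
\end{proposition}

Fix such a plane, through $p\in E_{ij}$. On it, $S$ has its minimum at $p$.
The level curves $S=\lb>S(p)$ are closed convex curves in $(\xi_i,\xi_j)$.
They are the orbits of the Hamiltonian flow
$$
 \dot\xi_i=-v_j,\qquad\dot\xi_j=v_i .
$$
Let $\varphi$ be the time of this flow, rescaled so that the period is $2\pi$,
and measured from the point where $v_j=0<v_i$. The arc where $v_i,v_j>0$ is
then $0<\varphi<\theta(\lb)$, with $\theta$ analytic in $\lb$. As
$\lb\downarrow S(p)$, the curves approach $B$-circles run at uniform speed,
so that $\theta(\lb)\to\theta_{ij}(p)$. The two involutions preserve $S$ and
reverse area, so they reverse the flow:
\begin{equation}\label{dihedral}
 \sg_j:\varphi\mapsto-\varphi,\qquad
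 \sg_i:\varphi\mapsto2\theta(\lb)-\varphi .
\end{equation}
Thus $\sg_i\sg_j$ has rotation number $\theta(\lb)/\pi$ on the curve
$S=\lb$. The following lemma does not use D-finiteness. The piecewise linear
maps in its proof are those of the valuation arguments in \cite{BMM,KW}.

\begin{lemma}\label{tropical}
As $\lb\to\iy$, the number $\theta(\lb)/\pi$ tends, modulo $1$, to a rational
number.
\end{lemma}

\pf{} On the plane, $S$ and the $A^\pm$ are sums of exponentials with positive
coefficients. Replace the logarithm of each sum by its largest exponent. This
gives
$$
 \log S=h(\xi)+O(1),\qquad\sg_l(\xi)=\sg_l^\iy(\xi)+O(1)\quad(l=i,j).
$$
Here $h$ and $\sg_l^\iy$ are continuous, piecewise linear and positively
homogeneous, and $h>0$ away from $0$ by (H1). The $\sg_l^\iy$ are involutions
preserving $h$ and $\BZ^2$. Project the level curves radially to the unit
circle. As $\lb\to\iy$, the circle maps induced by $\sg_i\sg_j$ converge
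uniformly to the map induced by $\sg_i^\iy\sg_j^\iy$, so the rotation numbers
converge as well. The limit map permutes each finite set
$\{\xi\in\BZ^2:h(\xi)=c\}$. It therefore has a periodic point, and its
rotation number is rational. \qed

\pf{ of Proposition \ref{edge}} For $\lb$ close to $S(p)$, all $v_l$ with
$l\neq i,j$ are positive on the level curve. By repeated reflection, $a$
continues along the curve to an analytic function $a(\varphi,\lb)$ of
$\varphi\in\BR$ and $\lb$. By (\ref{dihedral}) it is odd in $\varphi$ and has
period $2\theta(\lb)$. It is positive for $0<\varphi<\theta(\lb)$.

The functions $a(\varphi+2\pi n,\lb)$, $0\leq n\leq r$, are restrictions to
the plane of $r+1$ germs of solutions at the same point. So there are
constants $\gamma_n$, not all zero, with
$$
 \sum_{n=0}^r\gamma_n\,a(\varphi+2\pi n,\lb)=0 .
$$
By analyticity this holds for all $\varphi$ and all $\lb$ near $S(p)$.
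Multiply by $e^{-\sqrt{-1}\,\pi\varphi/\theta}$ and integrate over a period:
$$
 \Bigl(\sum_{n=0}^r\gamma_n\,e^{2\pi^2\sqrt{-1}\,n/\theta(\lb)}\Bigr)
 \int_0^{\theta(\lb)}a(\varphi,\lb)\sin\frac{\pi\varphi}{\theta(\lb)}\,
 d\varphi=0 .
$$
The integral is positive. Hence $e^{2\pi^2\sqrt{-1}/\theta(\lb)}$ takes only
finitely many values, and $\theta(\lb)$ is constant near $S(p)$. Being
analytic, it equals $\theta_{ij}(p)$ for all $\lb>S(p)$. By Lemma
\ref{tropical} this constant lies in $\pi\mathbb Q$, and by (\ref{dihedral})
the map $\sg_i\sg_j$ has finite order on the plane. Since $\theta_{ij}$ is
continuous and $E_{ij}$ is connected, (i) follows.

For (ii), write $\theta_{ij}=\pi k/m$ in lowest terms, with $k\geq2$. If $a$
extended to a neighborhood of $p$, then $a(\varphi,\lb)$ would have period
$2\pi$ for $\lb$ near $S(p)$. As it also has period $2\pi k/m$, it would have
period $2\pi/m$. An odd function with this period vanishes at
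$\varphi=\pi/m$. But $0<\pi/m<\theta_{ij}$, so $a$ is positive there. \qed

\section{The group near the minimum of $S$}

Let $N$ be the kernel of $G\to H$. Its elements are tangent to the identity
at $u_*$, and so have sign $+1$.

\subsection{The linear part}

\begin{proposition}\label{Hfinite}
The group $H$ is finite.
\end{proposition}

We use the theorem of Eaton and Perlman \cite{EP}: an infinite irreducible
subgroup of $O(n)$ generated by reflections is dense in $O(n)$.

\pf{} Join $i$ and $j$ when $B_{ij}(u_*)\neq0$. For each connected component
$I$ of this graph, the reflections in the $e_i$, $i\in I$, generate a group
$H_I$ acting irreducibly on $V_I={\rm span}(e_i:i\in I)$. The group $H$ is
the product of the $H_I$.

If $|I|\leq2$, then $H_I$ is finite by Proposition \ref{edge}(i). If all the
$\theta_{ij}$ with $i,j\in I$ have the form $\pi/m_{ij}$, then $H_I$ is a
Coxeter group with positive definite form, hence finite \cite[\S6.4]{Hum}.
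So suppose that $|I|\geq3$, and that some $\theta_{ij}$ with $i,j\in I$ is
not of this form.

We claim that $g^{-1}E_{ij}\subset\Sigma$ for all $g\in G$. Otherwise there
are $p\in E_{ij}$ and a small cube $U$ about $p$, in the coordinates $v$,
such that $g^{-1}U$ misses $\Sigma$. The solution $a_g$, given on the
connected set $g^{-1}(U\cap\Om)$, then extends to $g^{-1}U$. So $a$ extends
to $U$, contrary to Proposition \ref{edge}(ii).

Let $\Pi_0\neq0$ be the lowest homogeneous term of $\Pi$ at $u_*$. The
tangent cone of $E_{ij}$ at $u_*$ has non-empty interior in the subspace
$\{e_i,e_j\}^\perp$. By the claim, $\Pi_0$ vanishes on $h\{e_i,e_j\}^\perp$
for all $h\in H$. Since $|I|\geq3$, we have
$\{e_i,e_j\}^\perp=V_I^\perp\oplus V'$ with $0\neq V'\subset V_I$. If $H_I$
were infinite, it would be dense in $O(V_I)$. The images of this subspace
would then be dense in $\BR^d$, forcing $\Pi_0=0$. \qed

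\subsection{The elements tangent to the identity}

\begin{proposition}\label{mirrors}
Every $g\in N$ preserves each mirror $M_i$ and each of its two sides.
\end{proposition}

We need a lemma on the signs of trigonometric sums.

\begin{lemma}\label{signs}
Given a finite set $\cal K$ of complex numbers of modulus $1$, there is an
integer $L$ with the following property. No real sequence
$b_n=\sum_{\kappa\in\cal K}\beta_\kappa\kappa^n$ is positive on $L$
consecutive integers and negative on $L$ other consecutive integers.
\end{lemma}

\pf{} We may assume that $1\in\cal K$ and $\sum|\beta_\kappa|^2=1$. Then
$|b_n|\leq c:=|{\cal K}|^{1/2}$. Let $\langle\cdot\rangle$ denote the average
over any $L$ consecutive integers. Summing geometric series,
$$
 \langle b_n\rangle=\beta_1+O(1/L),\qquad\langle b_n^2\rangle=1+O(1/L),
$$
with constants depending only on $\cal K$. For large $L$ it follows that
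$\langle|b_n|\rangle\geq1/(2c)$. A positive run then gives $\beta_1>0$, and a
negative run gives $\beta_1<0$. \qed

\pf{ of Proposition \ref{mirrors}} We use the coordinates $v$, in which
$u_*=0$ and $g(v)=v+O(|v|^2)$. Write $v=(v_i,v')$ and
\begin{equation}\label{normal}
 v_i\circ g=\eta(v)\,v_i+\psi(v'),\qquad\eta(0)=1 .
\end{equation}
It is enough to show that $\psi=0$ near $0$. Indeed, $v_i\circ g$ then
vanishes on the connected analytic manifold $M_i$, and the same applies to
$g^{-1}$. The two sides are not exchanged, because $g$ is tangent to the
identity.

Suppose that $\psi\neq0$, with lowest homogeneous term $\psi_k$. Then
$k\geq2$. Choose $\omega\in\BR_{>0}^{d-1}$ with $\psi_k(\omega)\neq0$.

\medskip\noindent\underline{\it Step 1}: {\em The functions
$\tilde a_i\circ g^n$ span a finite-dimensional space, on which $g$ acts.}
Let $\cal C$ be a narrow open convex cone about the ray through $(0,\omega)$.
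Since $\sg_i$ moves $v$ by $O(|v_i|)$, a slightly wider cone is contained in
$\Om_i$ near $0$. Hence, for each $n\in\BZ$, the function
$$f_n=\tilde a_i\circ g^n$$
is analytic on ${\cal C}\cap\{|v|<\varepsilon_n\}$ for some
$\varepsilon_n>0$. It agrees with a branch on a dense open subset, so it is a
solution. Regard the $f_n$ as germs on $\cal C$ at $0$. Their span $V$ has
dimension at most $r$.

A linear relation $\sum\gamma_nf_n=0$ can be composed with $g^{\pm1}$. This
gives $\sum\gamma_nf_{n\pm1}=0$ on a narrower cone near $0$, hence on
$\cal C$ near $0$ by analyticity. So $Tf_n=f_{n+1}$ defines an invertible
linear map $T$ of $V$.

\medskip\noindent\underline{\it Step 2}: {\em The sequence $(f_n)_{n\in\BZ}$
is bounded in $V$.} Choose a direction in $\cal C$ on which the lowest
homogeneous term of $\Pi$ does not vanish. A sufficiently narrow and short
truncated cone $C\subset\cal C$ about this direction misses $\Sigma$. Each
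element of $V$ extends uniquely to a solution on $C$, and its supremum on a
fixed closed ball in $C$ is a norm on $V$. By Lemma \ref{bounded}, the $f_n$
are bounded in this norm.

The Jordan decomposition of $T$ now shows that
\begin{equation}\label{spectral}
 f_n=T^nf_0=\sum_{\kappa\in\cal K}\kappa^n\phi_\kappa\qquad(n\in\BZ),
\end{equation}
where $\phi_\kappa\in V\otimes\BC$ and $\cal K$ is a finite subset of the
unit circle.

\medskip\noindent\underline{\it Step 3}: {\em Signs.} Let $L$ be as in Lemma
\ref{signs}, and consider the point $p_\rho=(0,\rho\omega)$ of the wall. By
(\ref{normal}) and induction, for each fixed $n\in\BZ$ and as
$\rho\downarrow0$,
$$
 v'(g^np_\rho)=\rho\omega+O(\rho^2),\qquad
 v_i(g^np_\rho)=n\,\psi_k(\omega)\rho^k+O(\rho^{k+1}).
$$
Take $\rho$ so small that (\ref{spectral}) holds at $p_\rho$ for $|n|\leq L$,
and that $v_i(g^np_\rho)$ has the sign of $n\psi_k(\omega)$ for
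$1\leq|n|\leq L$. The function $\tilde a_i$ has the sign of $v_i$. So the
sequence
$$
 b_n={\rm Re}\sum_\kappa\kappa^n\phi_\kappa(p_\rho)
$$
has one strict sign for $1\leq n\leq L$ and the opposite sign for
$-L\leq n\leq-1$. Since $\cal K$ may be taken closed under conjugation, this
contradicts Lemma \ref{signs}. \qed

\section{Birational maps preserving the mirrors}

The statement of this section is purely geometric and does not use
D-finiteness.

\begin{proposition}\label{rigid}
Let $d\geq3$, and let $N$ be a subgroup of $G$ whose elements have sign $+1$
and preserve each $M_i$ and each of its sides. Then $N$ is finite.
\end{proposition}

We shall construct $d-1$ algebraically independent $N$-invariant functions on
a complex level hypersurface of $S$. They come from forms with logarithmic
poles on the mirrors.

Choose $\lb>S(u_*)$ outside a countable set, so that the fiber $Y$ below is
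smooth and $N$ acts faithfully on the sphere $\Lb=\Lb_\lb$. Let $X$ be the
irreducible component of $\{S=\lb\}\subset(\BC^*)^d$ containing $\Lb$. The
sphere is Zariski dense in $X$. The group $N$ acts on $X$ by birational maps,
which are biholomorphic near $\Lb$ and preserve the form
$$
 \varpi={\rm Res}_X\frac{d\xi_1\wedge\cdots\wedge d\xi_d}{S-\lb}.
$$
This form has no zeros on $X$. Let $D_j\subset X$ be the Zariski closure of
the connected manifold $\Lb\cap M_j$. It is an irreducible divisor, preserved
by $N$, and near $\Lb$ it is given by $v_j=0$. Through the Gauss map, the
$D_j$ cut $\Lb$ as the coordinate hyperplanes cut the unit sphere. In
particular they have normal crossings near $\Lb$, and all but $D_i$ meet on
$\Lb$ in exactly two points,
$$
 p_i\ \ (v_i>0)\qquad\mbox{and}\qquad p_i'\ \ (v_i<0).
$$
Both points are fixed by $N$.

\begin{lemma}\label{space}
There is a smooth projective variety $Y\supset X$ on which $\varpi$ is
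holomorphic. There is a finite-dimensional $N$-invariant space
${\cal L}\subset\BC(X)$ such that:
\begin{itemize}
\item[\rm(a)] for $f\in\cal L$, the function $v_1\cdots v_d\,f$ is
holomorphic near $\Lb$;
\item[\rm(b)] if $f\varpi$ has at most simple poles along the closures of the
$D_j$, and no other poles on $Y$, then $f\in\cal L$.
\end{itemize}
\end{lemma}

\pf{} Take a smooth projective compactification of $(\BC^*)^d$ on which $S$
is a morphism to $\BP^1$. The divisors along which
$d\xi_1\wedge\cdots\wedge d\xi_d$ has a pole are monomial valuations. This is
the standard description of the divisors of log discrepancy zero over a
normal crossing pair \cite[Ch.~2]{Ko}. Along the monomial valuation of weight
$\mu\neq0$, the function $S$ has order $\min_{s\in\cal S}\langle\mu,s\rangle$,
which is negative by (H1). So all these divisors lie in the fiber over $\iy$.
Let $Y$ be the closure of $X$, a component of a smooth fiber. The residue
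$\varpi$ is holomorphic on $Y$.

Let $\cal V$ be the set of divisorial valuations of $\BC(X)$ along which
$\varpi$ has order zero. It is permuted by $N$ and contains all the prime
divisors of $X$. Define
$$
 {\cal L}=\Bigl\{f:\ \ \nu(f)\geq-1\mbox{ for }\nu=D_1,\ldots,D_d,\quad
 \nu(f)\geq0\mbox{ for all other }\nu\in{\cal V}\Bigr\}.
$$
This space is $N$-invariant and satisfies (a). A holomorphic form of top
degree on the smooth variety $Y$ vanishes along every divisor exceptional
over $Y$. So every $\nu\in\cal V$ is a prime divisor of $Y$, and (b) follows.

The polynomial $u_1\cdots u_d\,(S-\lb)$ has degree two in each variable. The
form $du_1\wedge\cdots\wedge du_d/(u_1\cdots u_d\,(S-\lb))$ therefore has no
zeros on $(\BP^1)^d$. Let $\bar X$ be the normalization of the closure of $X$
in $(\BP^1)^d$. By adjunction, $\varpi$ vanishes along no prime divisor of
$\bar X$. It has no poles there either, being holomorphic on $Y$. So all the
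prime divisors of $\bar X$ belong to $\cal V$. Hence
${\cal L}\subset H^0(\bar X,{\cal O}(D_1+\cdots+D_d))$, which has finite
dimension. \qed

The next lemma rests on the following theorem of Deligne \cite[\S3.2]{De}.
Its use to produce forms with prescribed residues at corners is as in
\cite{BD}. Let $D$ be a simple normal crossing divisor, with ordered
components, on a smooth projective variety of dimension $n$. Attach a number
to each point where $n$ components meet. Suppose that on each connected curve
where $n-1$ components meet, the numbers at its points add up to zero, with
signs determined by the ordering of the components. Then these numbers are the
$n$-fold residues of an $n$-form with logarithmic poles on
$D$.\footnote{Indeed, these systems of numbers form the top weight quotient
of $H^n$ of the complement of $D$. This quotient has type $(n,n)$, so the
space $F^nH^n$ of logarithmic $n$-forms maps onto it.}

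\begin{lemma}\label{forms}
For each $i$ there is an $N$-invariant $f_i\in\cal L$ such that
$f_i\prod_{j\neq i}v_j$ is holomorphic near $\Lb$ and non-zero at $p_i$.
\end{lemma}

\pf{} Take a log resolution of the closure of $\bigcup_{j\neq i}D_j$ in $Y$
which is an isomorphism near $\Lb$. Attach the number $1$ to $p_i$, the number
$-1$ to $p_i'$, and $0$ to all other points. For each $l\neq i$, the set
$\Lb\cap\bigcap_{j\neq i,l}M_j$ is a circle through $p_i$ and $p_i'$. So each
curve stratum through one of these two points passes through the other.
Deligne's theorem gives a logarithmic form $f\varpi$ with residue $1$ at
$p_i$. By Lemma \ref{space}(b), $f\in\cal L$, and $f$ has no pole along
$D_i$.

Thus the affine subspace
$$
 {\cal A}=\{f\in{\cal L}:\ f\mbox{ has no pole along }D_i,\ \
 f\varpi\mbox{ has residue $1$ at }p_i\}
$$
is not empty. It is $N$-invariant, because $N$ preserves $\varpi$, $p_i$ and
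each $D_j$. The function
$$
 f\longmapsto\int_\Lb|f|^{1/2}|\varpi|
$$
is finite and continuous on $\cal L$, by Lemma \ref{space}(a). It is
homogeneous of degree $1/2$, positive for $f\neq0$, and $N$-invariant. So the
image of $N$ in $GL({\cal L})$ has compact closure. Averaging an element of
$\cal A$ over this compact group gives $f_i$. \qed

\pf{ of Proposition \ref{rigid}} Near $p_d$ the functions
$v_1,\ldots,v_{d-1}$ are coordinates on $X$. For $l<d$, put
$$
 \chi_l=\frac{f_l}{f_d}=\frac{v_l}{v_d}\cdot
 \frac{f_l\prod_{j\neq l}v_j}{f_d\prod_{j\neq d}v_j}.
$$
This $N$-invariant function is holomorphic near $p_d$ and vanishes on
$v_l=0$. The real $l$th coordinate axis is an arc of the circle
$\Lb\cap\bigcap_{j\neq l,d}M_j$, which passes through $p_l$. The function
$f_l\prod_{j\neq l}v_j$ is analytic on this circle and non-zero at $p_l$. So
$\chi_l$ does not vanish identically on the $l$th axis.

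We show by induction that $\chi_1,\ldots,\chi_l$ are algebraically
independent on $Z_l=\{v_{l+1}=\cdots=v_{d-1}=0\}$. Suppose that
$R(\chi_1,\ldots,\chi_l)=0$ on $Z_l$, with $R\neq0$. Since $\chi_l\not\equiv0$
on $Z_l$, we may divide by a power of $\chi_l$ and assume
$R(\,\cdot\,,0)\neq0$. Restricting to $Z_{l-1}$, where $\chi_l=0$, gives a
non-trivial relation among $\chi_1,\ldots,\chi_{l-1}$. This contradicts the
induction hypothesis, or is absurd if $l=1$.

So $\BC(X)$ is a finite extension of $\BC(\chi_1,\ldots,\chi_{d-1})$. The
group $N$ acts faithfully by automorphisms of this extension, and is therefore
finite. \qed

\pf{ of Theorem \ref{main}} Let $Q$ be D-finite. If $d=2$, then $\sg_1\sg_2$
has finite order by Proposition \ref{edge}(i), so $G$ is finite. If $d\geq3$,
then $H$ is finite by Proposition \ref{Hfinite}, and $N=\ker(G\to H)$ is
finite by Propositions \ref{mirrors} and \ref{rigid}. So $G$ is finite.
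Finally, an analytic map of finite order which is tangent to the identity at
a fixed point is the identity, since its $n$th iterate has $n$ times its
first non-linear term. Hence $N$ is trivial. \qed

\example Let each step move one unit from one coordinate to another, or add
or remove one unit. So ${\cal S}=\{e_i-e_j\ (i\neq j),\ \pm e_i\}$, with unit
weights. Then $u_*=(1,\ldots,1)$, $B_{ii}=2d$ and $B_{ij}=-2$, so that
$\cos\theta_{ij}=1/d$. For $d\geq3$ this angle is not in $\pi\mathbb Q$.
Hence $G$ is infinite and $Q$ is not D-finite.

\section{Non-intersecting walkers with unequal weights}

We now prove Corollary \ref{walkers}. The gaps between the walkers perform a
walk in $\BZ_{>0}^d$, $d=n-1$, which satisfies (H1) and (H2). With
$u_0=u_n=1$,
$$
 S=\sum_{j=1}^n\alpha_j\bigl(U_j+U_j^{-1}\bigr),\qquad
 \alpha_j=\sqrt{p_jq_j},\quad
 U_j=\sqrt{\frac{p_j}{q_j}}\;\frac{u_{j-1}}{u_j}.
$$
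The involution $\sg_i$ fixes $c=U_iU_{i+1}$ and the $U_j$ with $j\neq i,i+1$,
and
\begin{equation}\label{swap}
 \sg_i:\quad U_i\longmapsto
 U_{i+1}\,\frac{\alpha_i+\alpha_{i+1}c}{\alpha_ic+\alpha_{i+1}} .
\end{equation}
For $n=3$, the condition in the corollary is the condition of Kauers and
Yatchak \cite{KY} for the group to have order six.

\pf{ of Corollary \ref{walkers}} Suppose first that the $\alpha_j$ are equal.
Then the classical reflection argument \cite{GZ} applies. The group $G$ is
the symmetric group permuting the $U_j$. It acts on the exponents of monomials
as a Weyl group, with the orthant as fundamental chamber. Since $\Phi_i$ is
$\sg_i$-invariant, (\ref{kernel}) gives
$$
 \sum_{g\in G}(\sgn g)\,Q(gu;t)=\frac1{1-tS}\sum_{g\in G}(\sgn g)\,(gu)^x .
$$
Only the term $g=1$ on the left contains monomials with all exponents of $u$
positive. So $Q$ is the positive part of a rational series, and is D-finite.

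Conversely, let $Q$ be D-finite, so that $G$ is finite. Consider three
consecutive walkers, which we label $1,2,3$. Fix a plane on which only
$U_1,U_2,U_3$ vary, with constant product. Put $\ell_j=\log U_j$,
$\delta=\log(\alpha_2/\alpha_1)$ and $\delta'=\log(\alpha_3/\alpha_2)$. Let
$\ell_1\to+\iy$ and $\ell_2,\ell_3\to-\iy$. By (\ref{swap}), up to terms
$o(1)$,
\begin{eqnarray*}
 \sg_1\sg_2\sg_1(\ell)&=&
 (\ell_3+\delta'-\delta,\ \ell_2+2\delta,\ \ell_1-\delta-\delta'),\\
 \sg_2\sg_1\sg_2(\ell)&=&
 (\ell_3-\delta'+\delta,\ \ell_2+2\delta',\ \ell_1-\delta-\delta').
\end{eqnarray*}
So in this region $(\sg_2\sg_1)^3$ is asymptotic to the translation by
$2(\delta-\delta')(0,1,-1)$. Having finite order, it forces
$\delta=\delta'$, that is, $\alpha_1\alpha_3=\alpha_2^2$.

Since $\sg_1\sg_2$ has finite order, the angle $\theta(\lb)$ of section 3 is
constant on this plane. The piecewise linear maps $\sg_1^\iy,\sg_2^\iy$ of
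Lemma \ref{tropical} are transpositions of the $\ell_j$, and their product has
order three. Hence $\theta=\pi/3$ or $2\pi/3$.

At the minimum of $S$ on the plane, $\alpha_j(U_j-U_j^{-1})$ has a common
value $\mu$ for $j=1,2,3$. Put
$m_j=\alpha_j(U_j+U_j^{-1})=(4\alpha_j^2+\mu^2)^{1/2}$. Then
$B_{11}=m_1+m_2$, $B_{22}=m_2+m_3$ and $B_{12}=-m_2$. By (\ref{angle}),
$$
 (m_1+m_2)(m_2+m_3)=4m_2^2 .
$$
The Cauchy--Schwarz inequality gives
$m_1m_3\geq4\alpha_1\alpha_3+\mu^2=m_2^2$. Therefore
$$
 (m_1+m_2)(m_2+m_3)\geq4m_2\sqrt{m_1m_3}\geq4m_2^2,
$$
and equality in the first step requires $m_1=m_2=m_3$. So
$\alpha_1=\alpha_2=\alpha_3$. As the three consecutive walkers were arbitrary,
all the $p_jq_j$ are equal. \qed

\end{document}
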